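\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\foa}{\mathfrak{a}}
\newcommand{\fob}{\mathfrak{b}}
\newcommand{\foc}{\mathfrak{c}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
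\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the arithmetic of the $F$-signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Carvajal-Rojas, Schwede and Tucker that the
$F$-signatures of the reductions modulo $p$ of a complex klt singularity
stay bounded away from zero as $p$ grows. In dimension $d$ they lie
asymptotically between $\nvol/(d!\,d^d)$ and $\nvol/d!$, where $\nvol$ is
the normalized volume of the singularity. We also show that, uniformly over
all ideals of these reductions, the $F$-pure threshold is asymptotically at
least $1/d$ times the log canonical threshold. The factor $1/d$ is optimal.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\noindent
We begin by recalling the invariant in the title. Let $(R,\fom)$ be the
local ring of a closed point on a normal variety of dimension $d$ over an
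algebraically closed field of characteristic $p>0$, and let $\Delta$ be an
effective $\QQ$-divisor on $\Spec R$. We always write $q=p^e$. An additive
map $\varphi$ between $R$-modules is $p^{-e}$-linear if
$\varphi(r^qf)=r\varphi(f)$ for $r\in R$. The splitting ideals of the pair
are
$$I_e=\{f\in R:\ \varphi(f)\in\fom \text{ for all $p^{-e}$-linear }
\varphi\colon R(\lceil (q-1)\Delta\rceil)\to R\}\,,$$
and its $F$-signature is
$$s(R,\Delta)=\lim_{e\to\infty}\ell(R/I_e)/q^d\,.$$
This limit exists, and it is positive exactly when the pair is strongly
$F$-regular; see \cite{HL}, \cite{AL}, \cite{Tucker} and \cite{BST}. For
$\Delta=0$ we write $s(R)$.

\smallskip\noindent
Now let $x\in(X,\Delta)$ be a Kawamata log terminal (klt) singularity over
$\CC$. Choose a model over a finitely generated $\ZZ$-algebra
$B\subset\CC$. For a closed point $\sigma\in\Spec B$ let
$(R_\sigma,\Delta_\sigma)$ be the local ring at $x$ of the geometric fibre
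over $\sigma$, with its divisor. We say that a statement holds for
\emph{almost all} $\sigma$ if it holds at the closed points of a dense open
subset. For a singularity defined over $\QQ$ this means all but finitely
many primes. Almost all reductions are strongly $F$-regular \cite{Takagi},
so that $s(R_\sigma,\Delta_\sigma)>0$. Can these numbers tend to zero as
the characteristic grows? The conjecture that they cannot goes back to
J.~Carvajal-Rojas, K.~Schwede and K.~Tucker \cite{CRST}; see
\cite[Conjecture 1.1]{LP}.

\smallskip\noindent
An example of H.~Brenner and M.~Katzman \cite{BK} shows what has to be
excluded. On the Fermat cone $x^7+y^7=z^7$, the element $x^3y^3$ lies outside
the tight closure of $I=(x^4,y^4,z^4)$ for $p\equiv2 \bmod 7$. For these
primes the difference of Hilbert--Kunz multiplicities
$e_{HK}(I)-e_{HK}(I+(x^3y^3))$ is positive, and yet it tends to zero. The
$F$-signature is the infimum of the differences $e_{HK}(I)-e_{HK}(I')$ over
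all $\fom$-primary ideals $I\subsetneq I'$ \cite{PT}. So the conjecture
says that nothing of this kind happens on a klt singularity, even if the
ideals are allowed to change with $p$.

\smallskip\noindent
The conjecture has been verified for toric and finite quotient
singularities, for diagonal hypersurfaces \cite{CSTZ}, for cones over full
flag varieties, and, by S.~Takagi and T.~Yamaguchi \cite{TY}, for reductive
quotient singularities. Y.~Liu and S.~Pande \cite{LP} proved it for
three-dimensional singularities which are not weakly exceptional, and for
cones over spherical Fano varieties and over smooth hypersurfaces of very
low degree. In the three-dimensional case they also compared the
$F$-signature with the normalized volume. Their introduction gives further
references; see also \cite{LeeP}. To our knowledge the conjecture has been
open in every dimension $d\geq3$.

\smallskip\noindent
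Our main result (Theorem \ref{main}) proves the conjecture for all klt
pairs, and it determines the size of the $F$-signature up to a factor
depending only on the dimension. For every $\eps>0$ and almost all $\sigma$,
$$(1-\eps)\,\frac{\nvol(x,X,\Delta)}{d!\,d^{d}}\ \leq\
s(R_\sigma,\Delta_\sigma)\ \leq\
(1+\eps)\,\frac{\nvol(x,X,\Delta)}{d!}\,.$$
Here $\nvol>0$ is the normalized volume of C.~Li \cite{Li}. The new part
is the lower bound. The upper bound, and the expectation that the two
invariants are comparable, are due to Y.~Liu; see the survey \cite{LLX}.

\smallskip\noindent
The proof also compares $F$-pure thresholds with log canonical thresholds
for all ideals of $R_\sigma$ at once (Corollary \ref{thresholds}), and it
bounds the $F$-rational signature of the reductions of a rational
singularity from below (Corollary \ref{rational}). We return to the Fermat
cone in Remark \ref{fermat}.

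\smallskip\noindent
The strategy has a parallel in \cite{BK}. There a question about all
Frobenius powers is reduced to a single one, and this is then decided over
a polynomial subring by inverting a matrix of binomial coefficients. Here
such a matrix shows that every power $I_e^n$ is, up to a controlled error,
the Frobenius power of a single ideal $\fob\supseteq\fom^n$. The error does
not grow with $n$ or with the characteristic, relative to $q$. For fixed
$n$ the ideals $\fob$ form a bounded family, and so they can be lifted to
characteristic zero.

\smallskip\noindent
Several ingredients have well-known ancestors. Bounding Frobenius
colengths by means of a regular subring goes back to \cite{HH}; see also
\cite{PT}. The action of differential operators on splitting ideals is
studied in \cite{BJN}. Proposition \ref{descent} extends to singular rings
the fact that, in a regular ring, the ideals stable under all $R^q$-linear
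operators are Frobenius powers \cite{ABL}. Passing to powers to make a
fixed error negligible is familiar from \cite{ELS}, and bounded families of
ideals were used to study the normalized volume in \cite{BL}.

\section{Reduction to a single Frobenius power}
\label{reduction}

\noindent
In this section and the next, $k$ is an algebraically closed field of
characteristic $p>0$ and
$$S=k[z_1,\ldots,z_d,y_1,\ldots,y_r]/P$$
is a normal domain of dimension $d\geq2$ with fraction field $L$. We assume
that the $z_i$ and $y_j$ generate a maximal ideal $\fom$, and we put
$R=S_\fom$. We also assume given $F_1,\ldots,F_r\in P$ such that the
matrix $M=(\partial F_i/\partial y_j)$ has determinant $h\neq0$ in $S$.
Then $z_1,\ldots,z_d$ is a separating transcendence basis of $L$. Let
$\Delta$ be an effective $\QQ$-divisor, possibly zero. Choose
$0\neq c\in\fom$ vanishing on $\Supp\Delta$, and set
$$g=ch^2\,.$$
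Later on $g$ will be the reduction of an element chosen once and for all in
characteristic zero.

\smallskip\noindent
Since $L$ is separable algebraic over $k(z)$, there is a unique $k$-algebra
homomorphism $\theta\colon L\to L[[T_1,\ldots,T_d]]$ with
$\theta(z_i)=z_i+T_i$ and $\theta(f)\equiv f \bmod (T)$. Its coefficients
are the Hasse derivatives. We write
$$\theta(f)=\sum_{\alpha\in\NN^d}\partial_\alpha(f)\,T^\alpha
\qquad\text{and}\qquad
\delta_\alpha=g^{|\alpha|}\partial_\alpha\,.$$
The notation $\alpha<q$ means that $\alpha_i<q$ for all $i$. The first lemma
says that the denominators of Hasse derivatives grow only linearly with the
order. Its proof is the usual argument for Tougeron's implicit function
theorem.

\begin{lemma}
\label{taylor}
Each $\delta_\alpha$ maps $R$ into $R$, and more generally it maps $R(D)$
into $R(D)$ for every divisor $D$ supported on $\Supp\Delta$. If
$\alpha<q$, then $\delta_\alpha$ is $L^q$-linear.
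\end{lemma}

\begin{proof}
Let $U=(U_1,\ldots,U_d)$ and $W=(W_1,\ldots,W_r)$ be variables. Expanding
$F=(F_1,\ldots,F_r)$ gives
$$F(z+h^2U,\,y+hW)=hMW+h^2\Phi(U,W)\,,$$
where $\Phi$ has coefficients in $S$, and each of its terms is either linear
in $U$ or of total degree at least two. Hence the equation
$W=-\operatorname{adj}(M)\,\Phi(U,W)$ can be solved by iteration. It has a
solution $W(U)\in S[[U]]^r$ without constant term, and then
$F(z+h^2U,y+hW(U))=0$. Since $M$ is invertible over $L$, the system
$F(z+h^2U,Y)=0$ has only one solution over $L[[U]]$ with constant term $y$.
So $y+hW(U)$ is obtained from $\theta(y)$ by substituting $T=h^2U$.

Now let $\theta_g(f)=\sum_\alpha\delta_\alpha(f)U^\alpha$, which is
obtained by substituting $T=ch^2U$. This is a ring homomorphism, and we have
shown that
$$\theta_g(f)\in f+c\,(U)\,S[[U]]$$
for the generators $f$ of $S$. The same therefore holds for all $f\in S$,
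and likewise for every localization of $S$.

Let $Q$ be a prime of height one in $R$ which lies in $\Supp\Delta$, and
let $\pi$ be a uniformizer of $R_Q$. Since $\pi$ divides $c$, the series
$\theta_g(\pi)$ is $\pi$ times a unit of $R_Q[[U]]$. Hence $\theta_g$ maps
$\pi^jR_Q$ into $\pi^jR_Q[[U]]$ for all $j\in\ZZ$. Intersecting over all
primes of height one proves the assertion on $R(D)$. Finally,
$\theta(f^q)=\theta(f)^q\equiv f^q \bmod (T_1^q,\ldots,T_d^q)$, which gives
the linearity.
\end{proof}

\noindent
We call an ideal $J\subseteq R$ \emph{$q$-stable} if
$\delta_\alpha(J)\subseteq J$ for all $\alpha<q$. By the Leibniz rule
$\delta_\alpha(ff')=\sum_{\beta\leq\alpha}\delta_\beta(f)\,
\delta_{\alpha-\beta}(f')$, every power of a $q$-stable ideal is $q$-stable.
The next proposition shows that such ideals are nearly Frobenius powers.

\begin{proposition}
\label{descent}
Let $J$ be a $q$-stable ideal and let $\fob=\{f\in R: f^q\in J\}$. Then
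$$g^{dq}J\ \subseteq\ \fob^{[q]}\ \subseteq\ J\,.$$
\end{proposition}

\begin{proof}
The set $\fob$ is an ideal, and the second inclusion is its definition. Let
$f\in J$. The monomials $z^\alpha$ with $\alpha<q$ form a basis of $L$ over
$L^q$, so we can write $f=\sum_{\alpha<q}f_\alpha^qz^\alpha$ with
$f_\alpha\in L$. For $\beta<q$ we obtain
$$\partial_\beta(f)=\sum_{\beta\leq\alpha<q}
\binom{\alpha}{\beta}z^{\alpha-\beta}f_\alpha^q\,.$$
The matrix of this linear system has entries in $k[z]$. If the indices are
ordered by total degree, it is triangular with ones on the diagonal. It is
therefore invertible over $k[z]$, and each $f_\alpha^q$ is a $k[z]$-linear
combination of the $\partial_\beta(f)$ with $\beta<q$.

For such $\beta$ we have $|\beta|<dq$, and so
$g^{dq}\partial_\beta(f)\in J$. It follows that $(g^df_\alpha)^q\in J$. As
$R$ is normal, $g^df_\alpha$ lies in $R$, and hence in $\fob$. Thus
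$g^{dq}f=\sum_\alpha(g^df_\alpha)^qz^\alpha\in\fob^{[q]}$.
\end{proof}

\noindent
The polynomial subring also gives a direct estimate for colengths.

\begin{proposition}
\label{colength}
Let $J$ be a $q$-stable ideal of finite colength, and let $\nu\geq0$ be the
least integer with $g^\nu\in J$. Then
$$\ell(R/J)\geq\frac{\min(\nu,q)^d}{d!}\,.$$
\end{proposition}

\begin{proof}
Let $n$ be the least order at the origin of a non-zero polynomial
$f\in J\cap k[z]$. Since $k[z]/(J\cap k[z])$ embeds into $R/J$ and maps onto
$k[z]/(z)^n$, we have $\ell(R/J)\geq\binom{n+d-1}{d}\geq n^d/d!$.

Suppose that $n<q$. Choose a monomial $z^\alpha$ of degree $n$ which occurs
in $f$. Then $\partial_\alpha(f)$ is a polynomial with non-zero constant
term, so it is a unit of $R$. From $g^n\partial_\alpha(f)\in J$ we get
$\nu\leq n$. In either case $n\geq\min(\nu,q)$.
\end{proof}

\begin{corollary}
\label{gap}
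Let $I$ be an $\fom$-primary ideal and $f\in\fom$. Let $\nu_e$ be the least
integer with $g^{\nu_e}f^q\in I^{[q]}$, and put
$\kappa=\limsup_e\nu_e/q$. Then
$$\frac{\min(\kappa,1)^d}{d!}\ \leq\ e_{HK}(I)-e_{HK}(I+(f))\ \leq\
\kappa\cdot e_{HK}(I\cdot R/gR)\,.$$
\end{corollary}

\begin{proof}
The ideal $J=(I^{[q]}:f^q)$ is $q$-stable, because the $\delta_\alpha$ with
$\alpha<q$ are $R^q$-linear. Its colength is
$\ell(R/I^{[q]})-\ell(R/(I+(f))^{[q]})$. So the first inequality follows
from Proposition \ref{colength}. The second follows from
$\ell(R/J)\leq\ell(R/(I^{[q]},g^{\nu_e}))\leq\nu_e\,\ell(R/(I^{[q]},g))$.
\end{proof}

\section{The case of a fixed prime}
\label{fixed}

\noindent
We now apply these results to splitting ideals. Recall that a pair
$(R,\Gamma)$ is strongly $F$-regular if for every effective divisor $G$
there are $e\geq1$ and a $p^{-e}$-linear map
$$\varphi\colon R(\lceil(q-1)\Gamma\rceil+G)\to R
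\quad\text{with}\quad\varphi(1)=1\,.$$
There are then infinitely many such $e$. Indeed, no such map exists when
$G\geq q\divi(c)$, so enlarging $G$ rules out any finite set of exponents.

\smallskip\noindent
Throughout this section $(R,\Delta)$ is strongly $F$-regular. In particular
$\lfloor\Delta\rfloor=0$. Let $J_e$ be defined in the same way as $I_e$, but
with $\lfloor q\Delta\rfloor$ in place of $\lceil(q-1)\Delta\rceil$. For
$\Delta=0$ the two ideals coincide. Both contain $\fom^{[q]}$.

\begin{lemma}
\label{splitting}
\begin{enumerate}
\item The ideals $I_e$ and $J_e$ are $q$-stable.
\item We have $gI_e\subseteq J_e\subseteq I_e$ and
$J_e^{[p]}\subseteq J_{e+1}$.
\item Let $0\neq u\in R$ and let $t\geq0$ be rational. If
$(R,\Delta+t\divi u)$ is strongly $F$-regular, then
$u^{\lfloor tq\rfloor}\notin I_e$ for infinitely many $e$.
\item We have $J_e\neq R$ for all $e$.
\end{enumerate}
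\end{lemma}

\begin{proof}
(1) Let $D$ be either of the two divisors, let $\varphi\colon R(D)\to R$ be
$p^{-e}$-linear, and let $\alpha<q$. By Lemma \ref{taylor},
$\varphi\circ\delta_\alpha$ is again a $p^{-e}$-linear map $R(D)\to R$.

(2) The coefficients of $\lceil(q-1)\Delta\rceil-\lfloor q\Delta\rfloor$ are
$0$ or $1$, and $g$ vanishes on $\Supp\Delta$. Hence
$$g\,R(\lceil(q-1)\Delta\rceil)\subseteq R(\lfloor q\Delta\rfloor)
\subseteq R(\lceil(q-1)\Delta\rceil)\,,$$
which gives the first two inclusions. Next let
$\varphi\colon R(\lfloor pq\Delta\rfloor)\to R$ be $p^{-e-1}$-linear. Since
$p\lfloor q\Delta\rfloor\leq\lfloor pq\Delta\rfloor$, the map
$f\mapsto\varphi(f^p)$ is defined on $R(\lfloor q\Delta\rfloor)$, and it is
$p^{-e}$-linear. So $f\in J_e$ implies $f^p\in J_{e+1}$.

(3) Put $\Gamma=\Delta+t\divi u$, $G=2\lceil\Gamma\rceil$ and
$j=\lfloor tq\rfloor$. Then
$$\lceil(q-1)\Delta\rceil+j\divi u\leq\lceil(q-1)\Gamma\rceil+G\,.$$
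For $\varphi$ as in the definition above, the map
$f\mapsto\varphi(u^{-j}f)$ is therefore defined on
$R(\lceil(q-1)\Delta\rceil)$, and it sends $u^j$ to $1$.

(4) By (2) and (3) with $t=0$, we have $J_e\neq R$ for infinitely many $e$.
On the other hand, $J_e=R$ would imply $J_{e+1}=R$.
\end{proof}

\begin{corollary}
\label{explicit}
If $(R,\Delta+t\divi g)$ is strongly $F$-regular, then
$s(R,\Delta)\geq t^d/d!$.
\end{corollary}

\begin{proof}
Let $\nu_e$ be the least integer with $g^{\nu_e}\in I_e$. Then
$\nu_e\leq q$, since $g\in\fom$. By Lemma \ref{splitting}(3) we have
$\nu_e>tq$ for infinitely many $e$. Now apply Proposition \ref{colength}
to $I_e$.
\end{proof}

\noindent
This corollary is already enough for the conjecture, as we shall see at the
start of the next section. The resulting bound depends on the choice of
$g$, however. We remove this dependence by applying Proposition
\ref{descent} to the powers of $J_e$.

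\begin{proposition}
\label{bounded}
For every $n\geq1$ there is an ideal $\fob$ with
$\fom^n\subseteq\fob\subseteq\fom$ which has the following properties.
\begin{enumerate}
\item For all large $e$ we have
$g^{dq}J_e^n\subseteq\fob^{[q]}\subseteq J_e^n$.
\item Let $N\geq1$ and $0\neq u\in\fob^N$. If $t>d/n$ is rational, then
the pair $(R,\Delta+\frac tN\divi u)$ is not strongly $F$-regular.
\item For every discrete valuation $w$ of $L$ with centre $\fom$,
$$\liminf_{e\to\infty}\frac{w(I_e)}{q}\ \geq\
\frac{w(\fob)-d\,w(g)}{n}\,.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\fob_e=\{f\in R:f^q\in J_e^n\}$. This ideal contains $\fom^n$, because
$\fom^{[q]}\subseteq J_e$, and it is proper by Lemma \ref{splitting}(4).
Since $J_e^{[p]}\subseteq J_{e+1}$, the $\fob_e$ form an ascending chain.
Let $\fob$ be its stable value. As $J_e^n$ is $q$-stable, (1) follows from
Proposition \ref{descent}.

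For (2), fix an exponent $e_0$ for which (1) holds. Put $q_0=p^{e_0}$ and
$J=J_{e_0}$, and let $\fob$ be generated by $\mu$ elements. By the
pigeonhole principle,
$$\fob^{(i+\mu)q_0}\subseteq(\fob^{[q_0]})^i\subseteq J^{ni}
\qquad\text{for all }i\geq0\,.$$
Since $k$ is infinite, $J$ has a reduction $Q$ generated by $d$ elements.
So there is an $l$ with $J^{j+l}\subseteq Q^j$ for all $j$. For
$q=q_0q'$ this gives
$$J^{dq'+l}\subseteq Q^{dq'}\subseteq Q^{[q']}\subseteq J^{[q']}
\subseteq J_e\,.$$
Taking $i=\lceil(dq'+l)/n\rceil$, we find a constant $C$, independent of
$e\geq e_0$, such that $\fob^j\subseteq J_e\subseteq I_e$ whenever
$j\geq dq/n+C$. Since $t>d/n$, it follows that
$u^{\lfloor tq/N\rfloor}\in I_e$ for all large $e$. Now (2) follows from
Lemma \ref{splitting}(3).

For (3), the first inclusion in (1) gives
$dq\,w(g)+n\,w(J_e)\geq q\,w(\fob)$. By Lemma \ref{splitting}(2) we also
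have $w(I_e)\geq w(J_e)-w(g)$.
\end{proof}

\section{The case $p\to\infty$}
\label{large}

\noindent
From now on $X=\Spec S$ is a normal complex variety of dimension $d\geq2$,
the pair $(X,\Delta)$ is klt, and $(R,\fom)$ is the local ring of a closed
point $x$. Let $v$ be a divisorial valuation with centre $x$. We write
$A(v)$ for its log discrepancy with respect to $(X,\Delta)$, and we put
$$\foa_\lambda(v)=\{f\in R:v(f)\geq\lambda\}\,,\qquad
\vol(v)=\lim_{\lambda\to\infty}
\frac{\ell(R/\foa_\lambda(v))}{\lambda^d/d!}\,.$$
We use the same notation in positive characteristic. Log canonical
thresholds are taken at $x$ and with respect to $\Delta$. The normalized
volume is $\nvol(x,X,\Delta)=\inf_vA(v)^d\vol(v)$. We need four known
results.

\begin{itemize}
\item[(A)] If a pair $(X,\Gamma)$ is klt near $x$, then
$(R_\sigma,\Gamma_\sigma)$ is strongly $F$-regular for almost all $\sigma$
\cite{Takagi}.
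\item[(B)] The normalized volume is positive \cite{Li}. It equals the
infimum of $\lct(\foa)^de(\foa)$ over all $\fom$-primary ideals $\foa$,
where $e(\foa)$ is the Hilbert--Samuel multiplicity \cite{Liu}.
\item[(C)] For every $\fom$-primary ideal $\foa$ there is a Koll\'ar
component $E$ over $x$ such that $v=\ord_E$ satisfies
$A(v)=\lct(\foa)\,v(\foa)$ \cite{LX}. We use only the following property of
$E$. There is a projective birational morphism $\pi\colon Y\to X$ with $Y$
normal, which is an isomorphism over $X\setminus\{x\}$, such that
$\pi^{-1}(x)$ is the prime divisor $E$ and $-E$ is $\QQ$-Cartier and
$\pi$-ample.
\item[(D)] In positive characteristic, an $F$-pure pair $(R,\Gamma)$ with
$K_R+\Gamma$ $\QQ$-Cartier is log canonical \cite{HW}.
\end{itemize}

\noindent
Choose algebra generators $z_1,\ldots,z_d,y_1,\ldots,y_r$ of $S$ which
vanish at $x$, such that the $z_i$ form a transcendence basis. Since the
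characteristic is zero, there are relations $F_1,\ldots,F_r$ with
$h=\det(\partial F_i/\partial y_j)\neq0$ in $S$. Choose a non-zero $c\in S$
vanishing at $x$ and on $\Supp\Delta$, and set $g=ch^2$. We include these
data in the model over $B$. Then Sections \ref{reduction} and \ref{fixed}
apply to almost all $(R_\sigma,\Delta_\sigma)$, with the reduction of this
one element $g$. Put $\gamma=\lct(g)>0$.

\smallskip\noindent
Fix a rational number $t$ with $0<t<\gamma$. By (A) and Corollary
\ref{explicit} we have $s(R_\sigma,\Delta_\sigma)\geq t^d/d!$ for almost all
$\sigma$. This proves the conjecture. The rest of the section is devoted to
the comparison with the normalized volume.

\smallskip\noindent
We are free to enlarge the base. Indeed, let $B\subseteq B'\subset\CC$ be
finitely generated. By Chevalley's theorem, the image of a dense open set
$\Omega'\subseteq\Spec B'$ contains a dense open set
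$\Omega\subseteq\Spec B$. Every geometric point of $\Omega$ then lifts to
$\Omega'$.

\begin{lemma}
\label{spread}
Let $v=\ord_E$ for a Koll\'ar component $E$ over $x$, and let finitely many
non-zero ideals $\foa_i$ of $R$ be given. After enlarging $B$, for almost
all $\sigma$ there is a divisorial valuation $v_\sigma$, centred at the
maximal ideal of $R_\sigma$, with
$$A(v_\sigma)=A(v)\,,\qquad \vol(v_\sigma)=\vol(v)\,,\qquad
v_\sigma(\foa_{i,\sigma})=v(\foa_i)\,.$$
\end{lemma}

\begin{proof}
Spread out $\pi\colon Y\to X$ and $E$. For almost all $\sigma$, the fibre
$Y_\sigma$ is normal and birational to $X_\sigma$, and $E_\sigma$ is a prime
divisor. Put $v_\sigma=\ord_{E_\sigma}$. On a smooth open set meeting $E$
we have $\foa_i\shO_Y=\shO_Y(-v(\foa_i)E)$, and $E$ has coefficient
$A(v)-1$ in $K_Y-\pi^*(K_X+\Delta)$. These identities persist on almost all
fibres.

Choose $l>0$ such that $\shO_Y(-lE)$ is invertible and globally generated.
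Then $\foc=\pi_*\shO_Y(-lE)$ is $\fom$-primary and
$\foc\shO_Y=\shO_Y(-lE)$. This also persists on almost all fibres. So
$\foa_{lj}(v)$ is the integral closure of $\foc^j$, and
$\foa_{lj}(v_\sigma)$ is the integral closure of $\foc_\sigma^j$. Hence
$\vol(v)=e(\foc)/l^d$ and $\vol(v_\sigma)=e(\foc_\sigma)/l^d$. Finally,
$e(\foc_\sigma)=e(\foc)$ for almost all $\sigma$, by generic freeness of
the associated graded ring of $\foc$.
\end{proof}

\begin{proposition}
\label{valuation}
Let $0<\eps<1$. For almost all $\sigma$ there is a divisorial valuation
$w$, centred at the maximal ideal of $R_\sigma$, such that
$$A(w)^d\vol(w)\geq\nvol(x,X,\Delta)>0$$
and such that the splitting ideals of $(R_\sigma,\Delta_\sigma)$ satisfy
$$w(I_e)\geq(1-\eps)\,\frac{A(w)}{d}\,q\qquad\text{for all large }e\,.$$
\end{proposition}

\begin{proof}
Choose $n$ with $d^2/(n\gamma)<\eps$. After localizing $B$ we may assume
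that Section \ref{fixed} applies at every closed point, and that the model
of $R/\fom^n$ is a free $B$-module. For each $\sigma$ let
$\fob(\sigma)\subset R_\sigma$ be the ideal given by Proposition
\ref{bounded} for this $n$. Let $\Sigma$ be the set of closed points at
which no valuation $w$ as in the statement exists. We suppose that $\Sigma$
is dense in $\Spec B$ and derive a contradiction.

We first lift the ideals $\fob(\sigma)$ to characteristic zero. The proper
ideals which contain $\fom^n$ are parametrized by a $B$-scheme $H$ of finite
type, namely a finite disjoint union of closed subschemes of Grassmannians
of $R/\fom^n$. Each $\fob(\sigma)$ is a geometric point of $H$. Consider the
closure in $H$ of the points with $\sigma\in\Sigma$. It has an irreducible
component $Z$ which dominates $\Spec B$, and these points are dense in $Z$.
Give $Z$ its reduced structure, and embed its function field into $\CC$
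over $B$. The universal ideal then yields an ideal $\fob$ of $R$ with
$\fom^n\subseteq\fob\subseteq\fom$.

Let $B'\subset\CC$ be any finitely generated ring which contains the
coordinate ring of a non-empty affine open subset of $Z$. By Chevalley's
theorem, the image in $Z$ of a dense open set $\Omega'\subseteq\Spec B'$
contains one of our points. We conclude:
\begin{itemize}
\item[$(*)$] every dense open subset of $\Spec B'$ has a geometric point at
which $(R,\Delta,\fob)$ specializes to
$(R_\sigma,\Delta_\sigma,\fob(\sigma))$ for some $\sigma\in\Sigma$.
\end{itemize}

Next we claim that $\lct(\fob)\leq d/n$. If not, choose a rational number
$t$ with $d/n<t<\lct(\fob)$ and an integer $N>t$. Let $u\in\fob^N$ be a
product of $N$ general linear combinations of generators of $\fob$. By
Bertini's theorem on a log resolution of $(X,\Delta,\fob)$, the pair
$(X,\Delta+\frac tN\divi u)$ is klt near $x$. By (A) and $(*)$ there are
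$\sigma\in\Sigma$ and a non-zero element $u_\sigma\in\fob(\sigma)^N$ such
that $(R_\sigma,\Delta_\sigma+\frac tN\divi u_\sigma)$ is strongly
$F$-regular. This contradicts Proposition \ref{bounded}(2), and the claim
is proved.

Now let $v=\ord_E$ be given by (C) for the ideal $\fob$. The claim and the
definition of $\gamma$ give
$$v(\fob)\geq\frac nd\,A(v)\qquad\text{and}\qquad
v(g)\leq\frac{A(v)}{\gamma}\,.$$
By Lemma \ref{spread} and $(*)$ there are $\sigma\in\Sigma$ and a valuation
$w$ on $R_\sigma$ with the same log discrepancy and volume as $v$, and with
$w(\fob(\sigma))=v(\fob)$ and $w(g)=v(g)$. Thus
$A(w)^d\vol(w)\geq\nvol(x,X,\Delta)$. Moreover, Proposition
\ref{bounded}(3) yields
$$\liminf_{e\to\infty}\frac{w(I_e)}{q}\ \geq\
A(w)\Bigl(\frac1d-\frac{d}{n\gamma}\Bigr)\ >\ (1-\eps)\frac{A(w)}{d}\,.$$
This contradicts $\sigma\in\Sigma$.
\end{proof}

\noindent
For completeness we include a proof of the known estimate in the other
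direction.

\begin{proposition}
\label{upper}
Let $\eps>0$. For almost all $\sigma$ we have
$$s(R_\sigma,\Delta_\sigma)\leq(1+\eps)\,\nvol(x,X,\Delta)/d!\,.$$
\end{proposition}

\begin{proof}
By (B) there is an $\fom$-primary ideal $\foa$ with
$\lct(\foa)^de(\foa)\leq(1+\eps)\nvol(x,X,\Delta)$. Let $v$ be given by (C)
for $\foa$. From $\foa^j\subseteq\foa_{jv(\foa)}(v)$ we get
$v(\foa)^d\vol(v)\leq e(\foa)$, and therefore
$A(v)^d\vol(v)\leq(1+\eps)\nvol(x,X,\Delta)$.

Let $v_\sigma$ be as in Lemma \ref{spread}, and let
$f\in R_\sigma\setminus I_e$. Then the pair
$(R_\sigma,\Delta_\sigma+\frac1{q-1}\divi f)$ is $F$-pure. By (D) it is log
canonical, so that $v_\sigma(f)\leq(q-1)A(v)$. Hence
$\foa_{qA(v)}(v_\sigma)\subseteq I_e$, and so
$s(R_\sigma,\Delta_\sigma)\leq A(v)^d\vol(v)/d!$.
\end{proof}

\section{Conclusions and remarks}

\noindent
The two estimates combine to give our main result.

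\begin{theorem}
\label{main}
Let $x\in(X,\Delta)$ be a complex klt singularity of dimension $d\geq2$,
with a model over a finitely generated $\ZZ$-algebra $B\subset\CC$. For
every $\eps>0$ there is a dense open subset of $\Spec B$ whose closed
points $\sigma$ satisfy
$$(1-\eps)\,\frac{\nvol(x,X,\Delta)}{d!\,d^{d}}\ \leq\
s(R_\sigma,\Delta_\sigma)\ \leq\
(1+\eps)\,\frac{\nvol(x,X,\Delta)}{d!}\,.$$
In particular, the $F$-signatures of almost all reductions are bounded below
by a positive constant which is independent of the characteristic.
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{upper}. Choose $0<\eta<1$ with
$(1-\eta)^d\geq1-\eps$, and let $w$ be given by Proposition \ref{valuation}
for $\eta$. Put $\lambda=(1-\eta)A(w)/d$. Then
$I_e\subseteq\foa_{\lambda q}(w)$ for all large $e$, and hence
$$s(R_\sigma,\Delta_\sigma)\geq\frac{\lambda^d\vol(w)}{d!}
\geq(1-\eta)^d\,\frac{\nvol(x,X,\Delta)}{d!\,d^d}\,.$$
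The last assertion follows from (B).
\end{proof}

\noindent
Since $s(R_\sigma)\geq s(R_\sigma,\Delta_\sigma)$, the lower bound also
holds for $s(R_\sigma)$, whether or not $X$ is $\QQ$-Gorenstein. In terms of
tight closure it reads as follows.

\begin{corollary}
\label{hk}
For almost all $\sigma$, every ideal $I$ primary to the maximal ideal of
$R_\sigma$ and every non-unit $f\notin I$ satisfy
$$e_{HK}(I)-e_{HK}(I+(f))\geq(1-\eps)\,
\frac{\nvol(x,X,\Delta)}{d!\,d^d}\,.$$
\end{corollary}

\begin{proof}
If $uf^q\in I^{[q]}$ and $\varphi$ is one of the maps defining $I_e$, then
$f\varphi(u)\in I$, so $\varphi(u)$ is not a unit. Thus
$(I^{[q]}:f^q)\subseteq I_e$, and the difference is at least
$s(R_\sigma,\Delta_\sigma)$.
\end{proof}

\noindent
For a fixed ideal in characteristic zero, the $F$-pure thresholds of its
reductions converge to its log canonical threshold. Our next corollary is
uniform in the ideal, which need not lift to characteristic zero. For an
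ideal $\foa\subset R_\sigma$, the threshold $\fpt(\foa)$ with respect to
$\Delta_\sigma$ is the limit of $\max\{j:\foa^j\not\subseteq I_e\}/q$. The
threshold $\lct(\foa)$ is the infimum of $A(w)/w(\foa)$ over divisorial
valuations.

\begin{corollary}
\label{thresholds}
Let $0<\eps<1$. For almost all $\sigma$, every non-zero proper ideal $\foa$
of $R_\sigma$ satisfies
$$\fpt(\foa)\geq\frac{1-\eps}{d}\,\lct(\foa)\,.$$
\end{corollary}

\begin{proof}
Let $w$ be given by Proposition \ref{valuation}. If $e$ is large and
$j\,w(\foa)<(1-\eps)A(w)q/d$, then $\foa^j\not\subseteq I_e$. Hence
$\fpt(\foa)\geq(1-\eps)A(w)/(d\,w(\foa))$.
\end{proof}

\noindent
Corollary \ref{gap} reaches beyond klt singularities. The following result
bounds the $F$-rational signature of M.~Hochster and Y.~Yao \cite{HY} from
below, independently of $p$.

\begin{corollary}
\label{rational}
Let $x\in X$ be a complex rational singularity of dimension $d\geq2$. There
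is a constant $C>0$ such that, for almost all $\sigma$, every parameter
ideal $Q$ of $R_\sigma$ and every non-unit $f\notin Q$ satisfy
$e_{HK}(Q)-e_{HK}(Q+(f))\geq C$.
\end{corollary}

\begin{proof}
Choose $g$ as in Section \ref{large}, with $\Delta=0$. Choose a rational
number $0<t<1$ so small that the pull-back of $t\divi g$ to a log
resolution has round-down zero. Then the pair $(X,g^t)$ has rational
singularities at $x$ in the sense of \cite{ST}. By the comparison theorem of
that paper, almost all of its reductions are $F$-rational. Thus $R_\sigma$
is Cohen--Macaulay, and every non-zero $\xi\in H^d_\fom(R_\sigma)$ satisfies
$g^{\lceil tq\rceil}F^e(\xi)\neq0$ for infinitely many $e$.

Apply this to the image of $f$ under the embedding
$R_\sigma/Q\subseteq H^d_\fom(R_\sigma)$. We get
$g^{\lceil tq\rceil}f^q\notin Q^{[q]}$ for infinitely many $e$. So
$\kappa\geq t$ in Corollary \ref{gap}, and we may take $C=t^d/d!$.
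\end{proof}

\begin{remark}
The factor $1/d$ in Corollary \ref{thresholds}, and hence in Proposition
\ref{valuation}, cannot be improved, even at a smooth point. The polynomial
$f=z_1^{p+1}+\cdots+z_d^{p+1}$ lies in $\fom^{[p]}$, so that
$\fpt(f)\leq1/p$. On the other hand, $f$ defines a smooth projective
hypersurface, and so $\lct(f)=d/(p+1)$ for $p\geq d$.
\end{remark}

\begin{remark}
\label{fermat}
For the Fermat cone of \cite{BK} we may use the coordinates $x,y$ and take
$g=z^{13}$ up to a unit. Let $\kappa_p$ be the number in Corollary
\ref{gap} for $I=(x^4,y^4,z^4)$ and $f=x^3y^3$. By that corollary and the
results of \cite{BK}, we have $\kappa_p=0$ for $p\equiv3\bmod7$ and
$\kappa_p>0$ for $p\equiv2\bmod7$, while $\kappa_p\to0$.

The same description applies to a fixed $\fom$-primary ideal and a fixed
element on any normal singularity. Indeed, the factor
$e_{HK}(I\cdot R/gR)$ is at most the corresponding Hilbert--Samuel
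multiplicity, which is constant for almost all reductions. So along a
sequence of such reductions the difference of Hilbert--Kunz multiplicities
tends to zero if and only if $\kappa$ does. On a klt singularity,
$\kappa$ is kept away from zero by the log canonical threshold of $g$.
\end{remark}

\begin{remark}
Liu and Pande \cite[Conjecture 1.2]{LP} also conjectured that the
Frobenius $\alpha$-invariants of the reductions of a complex log Fano pair
are bounded away from zero. They proved that this statement in dimension
$d-1$ is equivalent to the conjecture on the $F$-signature for klt pairs of
dimension $d$, and they attribute the same equivalence independently to
\cite{TY}. By Theorem \ref{main} it therefore holds in all dimensions.
\end{remark}

\noindent
We have not shown that the $F$-signatures converge, and we do not expect
the constants in Theorem \ref{main} to be optimal. For a quotient of
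$\CC^d$ by a finite group $G$ without pseudo-reflections, one has
$s(R_\sigma)=1/|G|$ and $\nvol=d^d/|G|$.

\begin{question}
Does the lower bound in Theorem \ref{main} remain true without the factor
$d!$? If so, are finite quotient singularities the only klt singularities
with $\Delta=0$ for which it is asymptotically attained?
\end{question}

\begin{thebibliography}{99}

\bibitem{AL} I.~Aberbach, G.~Leuschke, \emph{The $F$-signature and strong
$F$-regularity}, Math. Res. Lett. 10 (2003).

\bibitem{ABL} J.~\`Alvarez Montaner, M.~Blickle, G.~Lyubeznik,
\emph{Generators of $D$-modules in positive characteristic}, Math. Res.
Lett. 12 (2005).

\bibitem{BST} M.~Blickle, K.~Schwede, K.~Tucker, \emph{$F$-signature of
pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. 231
(2012).

\bibitem{BL} H.~Blum, Y.~Liu, \emph{The normalized volume of a singularity
is lower semicontinuous}, J. Eur. Math. Soc. 23 (2021).

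\bibitem{BJN} H.~Brenner, J.~Jeffries, L.~N\'u\~nez-Betancourt,
\emph{Quantifying singularities with differential operators}, Adv. Math.
358 (2019).

\bibitem{BK} H.~Brenner, M.~Katzman, \emph{On the arithmetic of tight
closure}, J. Amer. Math. Soc. 19 (2006).

\bibitem{CSTZ} A.~Caminata, S.~Shideler, K.~Tucker, F.~Zerman,
\emph{$F$-signature functions of diagonal hypersurfaces}, preprint (2024).

\bibitem{CRST} J.~Carvajal-Rojas, K.~Schwede, K.~Tucker, \emph{Fundamental
groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec.
Norm. Sup\'er. 51 (2018).

\bibitem{ELS} L.~Ein, R.~Lazarsfeld, K.~Smith, \emph{Uniform approximation
of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math.
125 (2003).

\bibitem{HW} N.~Hara, K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings
vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11
(2002).

\bibitem{HH} M.~Hochster, C.~Huneke, \emph{Tight closure and elements of
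small order in integral extensions}, J. Pure Appl. Algebra 71 (1991).

\bibitem{HY} M.~Hochster, Y.~Yao, \emph{$F$-rational signature and drops in
the Hilbert--Kunz multiplicity}, Algebra Number Theory 16 (2022).

\bibitem{HL} C.~Huneke, G.~Leuschke, \emph{Two theorems about maximal
Cohen--Macaulay modules}, Math. Ann. 324 (2002).

\bibitem{LeeP} S.~Lee, S.~Pande, \emph{The $F$-signature function on the
big cone}, arXiv:2609.36321.

\bibitem{Li} C.~Li, \emph{Minimizing normalized volumes of valuations},
Math. Z. 289 (2018).

\bibitem{LLX} C.~Li, Y.~Liu, C.~Xu, \emph{A guided tour to normalized
volume}, in: Geometric Analysis, Progr. Math. 333, Birkh\"auser, 2020.

\bibitem{LX} C.~Li, C.~Xu, \emph{Stability of valuations and Koll\'ar
components}, J. Eur. Math. Soc. 22 (2020).

\bibitem{Liu} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano
varieties}, Compos. Math. 154 (2018).

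\bibitem{LP} Y.~Liu, S.~Pande, \emph{On positivity of the limit
$F$-signature}, arXiv:2605.16636.

\bibitem{PT} T.~Polstra, K.~Tucker, \emph{$F$-signature and Hilbert--Kunz
multiplicity: a combined approach and comparison}, Algebra Number Theory 12
(2018).

\bibitem{ST} K.~Schwede, S.~Takagi, \emph{Rational singularities associated
to pairs}, Michigan Math. J. 57 (2008).

\bibitem{Takagi} S.~Takagi, \emph{An interpretation of multiplier ideals via
tight closure}, J. Algebraic Geom. 13 (2004).

\bibitem{TY} S.~Takagi, T.~Yamaguchi, \emph{Uniform positivity of
$F$-signature under reduction modulo $p$}, preprint.

\bibitem{Tucker} K.~Tucker, \emph{$F$-signature exists}, Invent. Math. 190
(2012).

\end{thebibliography}

\end{document}
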